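\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}} \def\R{\mathbb{R}} \def\C{\mathbb{C}}

\begin{document}

\title{DIFFERENCES OF HARMONIC NUMBERS NEAR AN ALGEBRAIC NUMBER}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the distance between a fixed non-zero algebraic number and
the difference $H_m-H_n$ of two harmonic numbers. For every rational target the
distance exceeds $n^{-2-\delta}$ once $n$ is large, and the exponent $2$ is best
possible. This solves, for all rational targets, a problem which Erd\H{o}s and
Graham posed for the target $1$. For a real algebraic target of degree $d$ we
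obtain the lower bound $n^{-9d/4-\delta}$. Both bounds come from a construction
of small linear forms with coefficients in $\Q(e^\beta)$, where $\beta$ is the
target, and neither requires a continued fraction expansion. As an application we
give a closed formula, valid for all large $n$, for the point at which
$\frac1n+\frac1{n+1}+\cdots$ first reaches a given positive rational number.
\end{abstract}

\maketitle

\section{Introduction}

In 1918 J.\ K\"ursch\'ak \cite{Kur18}, extending a result of Theisinger
\cite{The15}, proved that the sum
\[
\frac1n+\frac1{n+1}+\cdots+\frac1m\qquad(1\le n<m)
\]
is never an integer. In 1980 Erd\H{o}s and Graham \cite[p.~41]{EG80} asked how
close it can come to the integer $1$. Given $n$, take the least $m$ for which the
sum is at least $1$, and write the sum as $1+\varepsilon(n)$. They expected that
\begin{equation}\label{EG1}
\liminf_{n\to\infty} n^2\varepsilon(n)=0,
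\end{equation}
and suggested that, for every $\delta>0$,
\begin{equation}\label{EG2}
\lim_{n\to\infty} n^{2+\delta}\varepsilon(n)=\infty .
\end{equation}
In 2024 Lim and Steinerberger \cite{LS25} proved \eqref{EG1}. They also showed
that the sum lies within $n^{-2}(\log n)^{-5/4+\delta}$ of $1$ for infinitely many
pairs $(m,n)$. Their construction rests on Euler's continued fraction for $e$.

This paper is about lower bounds such as \eqref{EG2}, for a general target
$\beta$. Write $H_n:=\sum_{j=1}^n\frac1j$. When $H_m-H_n$ is bounded its
denominator is $e^{O(n)}$, so for algebraic $\beta$ Liouville's inequality gives
only $|H_m-H_n-\beta|\ge e^{-O(n)}$, provided the left side is not zero. We
replace this by a power of $n$. We treat first the rational targets, for which we
find the exact exponent, and then algebraic targets of any degree.

\subsection{Main results}

Throughout, $m$ and $n$ denote non-negative integers.

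\begin{theorem}[Rational Targets]\label{th-rat}
Let $r$ be a non-zero rational number.
\begin{enumerate}[(i)]
\item Let $\delta>0$. For all sufficiently large $n$ and all $m$,
\[
|H_m-H_n-r|>n^{-2-\delta}.
\]
\item There is a constant $C$ such that $|H_m-H_n-r|\le Cn^{-2}$ for infinitely
many pairs $(m,n)$.
\end{enumerate}
\end{theorem}

The statement \eqref{EG2} is contained in the case $r=1$. Part (ii) is
elementary, and is included to show that part (i) is sharp.

\begin{theorem}[Algebraic Targets]\label{th-alg}
Let $\beta\ne0$ be a real algebraic number of degree $d$, and let $\delta>0$. For
all sufficiently large $n$ and all $m$,
\[
|H_m-H_n-\beta|>n^{-9d/4-\delta}.
\]
\end{theorem}

We make three comments on these theorems.
\begin{enumerate}
\item The lower bounds use no information about the continued fraction of
$e^\beta$. No explicit expansion is known even for $e^3$.

\item The classical measures for $\alpha=e^r$ do not apply directly. Put $p=2m+1$
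and $q=2n+1$. We will see that in the critical range
\[
|H_m-H_n-r|\asymp q^{-2}\Bigl|\,q(p-\alpha q)-\frac{\alpha-\alpha^{-1}}6+O(q^{-2})\Bigr| .
\]
An irrationality measure keeps $q(p-\alpha q)$ away from $0$, whereas we must keep
it away from $(\alpha-\alpha^{-1})/6$. Multiplying by $6\alpha$ gives a quadratic
polynomial in $\alpha$ of height about $q^2$. Mahler's transcendence measure
\cite{Mah32} bounds it below by $q^{-4-\delta}$, which is smaller than the error
term. The bound we need is $q^{-\delta}$.

\item We do not compute how large $n$ has to be.
\end{enumerate}

Theorem \ref{th-rat} is strong enough to turn an asymptotic formula into an exact
one.

\begin{corollary}[Closed Formula]\label{cor-formula}
Let $r$ be a non-zero rational number. For all sufficiently large $n$, the least
$m$ with $H_m-H_{n-1}\ge r$ is
\begin{equation}\label{formula}
\Bigl\lceil e^r\Bigl(n-\frac12\Bigr)-\frac12+\frac{\sinh r}{12n}\Bigr\rceil .
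\end{equation}
\end{corollary}

The case $r=-1$ gives the optimal cutoff in the secretary problem (see
Section \ref{sec6}).

\subsection{The correction polynomials $\phi_j(T)$}

The pairs $(p,q)$ with $H_m-H_n$ close to $\beta$ lie near a curve whose asymptote
is the line $p=e^\beta q$. To describe the curve we use the formal power series
\[
h(u):=\sum_{k\ge1}\frac{(4^k-2)B_{2k}}{2k}\,u^k
=\frac u6-\frac{7u^2}{60}+\frac{31u^3}{126}-\cdots,
\]
where the $B_{2k}$ are Bernoulli numbers.

\begin{definition}
The \emph{correction polynomials} $\phi_j(T)\in\Q[T,T^{-1}]$ are the coefficients
of the series $\phi=\sum_{j\ge0}\phi_j(T)u^j$ determined by $\phi_0(T)=T$ and
\begin{equation}\label{defphi}
\log(\phi/T)+h(u/\phi^2)=h(u).
\end{equation}
\end{definition}

For $j\ge1$ the coefficient of $u^j$ on the left of \eqref{defphi} is $\phi_j/T$
plus a polynomial in $T^{-1},\phi_1,\dots,\phi_{j-1}$ with rational coefficients.
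Hence $\phi$ exists and is unique. The first values appear in Table \ref{tab1}.

\begin{table}[h]
\caption{Correction Polynomials $\phi_j(T)$}\label{tab1}
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||l|}
\hline $j$&$\phi_j(T)$\\ \hline\hline
0&$T$\\ \hline
1&$(T-T^{-1})/6$\\ \hline
2&$(-37T+10T^{-1}+27T^{-3})/360$\\ \hline
3&$(10313T-987T^{-1}-1701T^{-3}-7625T^{-5})/45360$\\ \hline
\end{tabular}
\end{table}

Theorem \ref{th-rat} uses $\phi_0$ and $\phi_1$. Theorem \ref{th-alg} uses more of
the $\phi_j$ as $d$ grows, but only through the fact that their coefficients are
rational.

\subsection{Exponent conjecture}

For $\beta$ in a bounded interval and given $n$, only $O(n)$ values of $m$ are
relevant. The Borel--Cantelli lemma therefore shows that the bound of
Theorem \ref{th-rat}(i) holds for almost every real target. We expect algebraic
numbers to be typical in this respect.

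\begin{conjecture}[Exponent Conjecture]
In Theorem \ref{th-alg} the number $9d/4$ may be replaced by $2$.
\end{conjecture}

We prove this only for $d=1$. The factor $d$ enters in Theorem \ref{th-forms},
where each linear condition over $\Q(\beta)$ is paid for as $d$ conditions over
$\Q$.

\subsection{Related results}

The closest earlier work is that of Lim and Steinerberger \cite{LS25}. For the
target $1$, the reduction in Section \ref{sec2} to a second order question about
rational approximations of $e$ is the starting point of their construction. The
expansion of $H_n$ in even powers of $(n+\frac12)^{-1}$ was studied by DeTemple
and Wang \cite{DW91}. Boas and Wrench \cite{BW71} considered the related question
of when $H_m$ itself first exceeds a given number. That question involves Euler's
constant, and our method does not apply to it.

Proposition \ref{prop-siegel} is a weighted form of the method of Siegel
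\cite{Sie29} and Shidlovskii \cite{Shi89}. Passing to a subspace of extremal slope
is a device of Faltings and W\"ustholz \cite{FW94}. In Theorem \ref{th-forms} we
enlarge a system of linear forms, at negligible cost, until differentiation acts
on it. This is a version of the graded Pad\'e approximations of Chudnovsky
\cite{Chu84}. They were developed by Zudilin \cite{Zud95}, and used by Fischler
and Rivoal \cite{FR23} to show that irrational values at rational points of
$E$-functions with rational coefficients have irrationality exponent $2$.

Sections \ref{sec4} and \ref{sec5} follow Runge's plan \cite{Run87} of finding
integer polynomials which are small along a branch of a curve. Ordering the
polynomials by their size along the branch is as in the work of Corvaja and
Zannier \cite{CZ02}. There the coefficients of the branch are algebraic and
Schmidt's Subspace Theorem applies. Here they are transcendental, and
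Theorem \ref{th-forms} takes its place.

\section{Expressing Differences of Harmonic Numbers in Terms of $e^\beta$}\label{sec2}

Let $\psi=\Gamma'/\Gamma$, and for $x>-1$ put
$\Psi(x):=\psi\bigl(\frac{x+1}2\bigr)$. Then
\[
H_m-H_n=\Psi(2m+1)-\Psi(2n+1).
\]
The function $\Psi$ increases from $-\infty$ to $\infty$, and $\Psi'(x)\sim1/x$ as
$x\to\infty$. The coefficients of Stirling's series for $\psi(y+\frac12)$ are
given by the values $B_j(\frac12)$ of the Bernoulli polynomials. The symmetry
$B_j(1-T)=(-1)^jB_j(T)$ removes the odd terms, and
$B_{2k}(\frac12)=(2^{1-2k}-1)B_{2k}$. Thus for each fixed $J\ge1$,
\begin{equation}\label{stirling}
\Psi(x)=\log\frac x2+h_J(x^{-2})+O(x^{-2J})\qquad(x\to\infty),
\end{equation}
where $h_J$ is the part of $h$ of degree less than $J$.

For real $\beta$, define $x_\beta(q)$ by
\[
\Psi(x_\beta(q))=\Psi(q)+\beta .
\]

\begin{proposition}\label{prop-curve}
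Fix a real number $\beta$ and an integer $J\ge1$, and put $\alpha=e^\beta$. As
$q\to\infty$ the following hold.
\begin{enumerate}[(i)]
\item We have
\[
x_\beta(q)=\sum_{j=0}^{J-1}\phi_j(\alpha)q^{1-2j}+O(q^{1-2J}).
\]
\item Let $p=2m+1$ and $q=2n+1$. If $|H_m-H_n-\beta|\le1$ or
$|p-x_\beta(q)|\le1$, then
\[
|p-x_\beta(q)|\asymp q\,|H_m-H_n-\beta| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{stirling} we have $x_\beta(q)\sim\alpha q$. For any $x\asymp q$, the mean
value theorem gives
\begin{equation}\label{mvt}
|x-x_\beta(q)|\asymp q\,|\Psi(x)-\Psi(q)-\beta| .
\end{equation}
Either hypothesis in (ii) forces $p\asymp q$, so (ii) is the case $x=p$.

For (i), put $u=q^{-2}$ and $y=\sum_{j<J}\phi_j(\alpha)u^j$. By \eqref{stirling},
\[
\Psi(qy)-\Psi(q)-\beta=\log(y/\alpha)+h_J(u/y^2)-h_J(u)+O(u^J).
\]
The main term on the right is analytic at $u=0$, and by \eqref{defphi} it vanishes
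there to order at least $J$. Now take $x=qy$ in \eqref{mvt}.
\end{proof}

\section{Small Linear Forms with Coefficients in $\Q(e^\beta)$}\label{sec3}

We write $\|\cdot\|$ for the maximum norm. We need two classical results, both of
which can be found in \cite{Shi89}. The first is Lindemann's theorem, that
$e^\beta$ is transcendental for every algebraic $\beta\ne0$. The second is Siegel's
lemma: a system of $k$ homogeneous linear equations in $l>k$ unknowns, with
integer coefficients of absolute value at most $A$ (where $A\ge1$), has a non-zero
integer solution of norm at most $1+(lA)^{k/(l-k)}$.

\subsection{Linear forms moved by a matrix exponential}

\begin{proposition}\label{prop-siegel}
Let $\Theta$ be an endomorphism of $V=\Q^v$ which is diagonalizable over $\C$. Let
$f_1,\dots,f_s$ be linear forms on $V$ with rational coefficients, let
$c_1,\dots,c_s\ge0$ be real numbers, and let
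\[
\sigma>\frac{c_1+\cdots+c_s}{v}.
\]
Then there is a subspace $\Omega\neq0$ of $V$, with $\Theta\Omega\subseteq\Omega$,
having the following property. For every sufficiently large real $Q$, the space
$\Omega$ is spanned by vectors $x\in\Z^v$ satisfying
\[
\|x\|\le Q^\sigma,\qquad |f_i(e^{-\Theta}x)|\le Q^{\sigma-c_i}\quad(1\le i\le s).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: The choice of $\Omega$.} Number the forms so that
$c_1\ge\dots\ge c_s$. For a subspace $U\subseteq V$, let $I(U)$ be the set of $i$
such that $f_i|_U$ is not in the span of $f_1|_U,\dots,f_{i-1}|_U$, and put
\[
c(U):=\sum_{i\in I(U)}c_i .
\]
For $U\ne0$ call $c(U)/\dim U$ the \emph{slope} of $U$. Only finitely many slopes
occur. Let $\mu$ be the least slope of a non-zero $\Theta$-stable subspace. Among
the non-zero $\Theta$-stable subspaces of slope $\mu$, let $\Omega$ be one of least
dimension, say $\omega$. Since $\mu\le c(V)/v<\sigma$, we can fix $\eta>0$ so small
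that
\begin{equation}\label{eta}
\mu+(\omega+1)\eta<\sigma,
\end{equation}
and that every $\Theta$-stable subspace $U$ with $0\ne U\subsetneq\Omega$ has slope
greater than $\mu+2\eta$.

Let $t$ be the least positive integer with $t\log t\ge\log Q$, and put
$N=\lfloor(\mu+\eta)t\rfloor$. Implied constants below do not depend on $Q$. Let
$b$ be a common denominator for the entries of $\Theta$.
\smallskip

\textbf{Step 2: An auxiliary function.} We look for
$x_0,\dots,x_N\in\Omega\cap\Z^v$, not all zero, such that the functions
\[
P(z)=\sum_{a=0}^N x_a\frac{z^a}{a!},\qquad E(z)=e^{-z\Theta}P(z)
\]
satisfy
\begin{equation}\label{vanish}
f_i\bigl(E^{(k)}(0)\bigr)=0\qquad\text{for } 0\le k<c_it,\quad 1\le i\le s .
\end{equation}
We have
\begin{equation}\label{taylor}
E^{(k)}(0)=\sum_{a\le\min(k,N)}\binom ka(-\Theta)^{k-a}x_a\in\Omega .
\end{equation}
It is enough to impose \eqref{vanish} for $i\in I(\Omega)$, because any other
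$f_i|_\Omega$ is a combination of forms $f_j|_\Omega$ with $j\in I(\Omega)$ and
$c_j\ge c_i$. Write the $x_a$ in a basis of the lattice $\Omega\cap\Z^v$. We then
have at most $\omega\mu t+\omega$ equations in
$\omega(N+1)>\omega(\mu+\eta)t$ unknowns. After denominators are cleared, their
coefficients are $e^{O(t)}$ by \eqref{taylor}. Siegel's lemma gives a non-zero
solution with
\begin{equation}\label{size}
\|x_a\|\le e^{O(t)},\qquad\text{and hence}\qquad
\|E^{(k)}(0)\|\le e^{O(t+k)}\quad(k\ge0).
\end{equation}

\textbf{Step 3: The Wronskian.} Let $U\subseteq\Omega$ be the span of all the
vectors $E^{(k)}(0)$, and let $u=\dim U\ge1$. We claim that $U$ is $\Theta$-stable.
Decompose $P=\sum_\lambda P_\lambda$ along the eigenspaces of $\Theta$, so that
$E=\sum_\lambda e^{-\lambda z}P_\lambda$. If a linear form $g$ vanishes on $U$,
then $g(E)=0$. Distinct exponentials are linearly independent over $\C[z]$, so
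$g(P_\lambda)=0$ for every $\lambda$. Therefore $g(\Theta E)=0$, and $g$ vanishes
on $\Theta U$. This proves the claim. In particular $P=e^{z\Theta}E$ has
coefficients in $U$.

The forms $f_i|_U$ with $i\in I(U)$ are linearly independent. Complete them to a
system of coordinates on $U$, and in these coordinates form
\[
\Delta(z)=\det\bigl(E(z),E'(z),\dots,E^{(u-1)}(z)\bigr).
\]
The Taylor coefficients of $E$ span $U$, so its $u$ coordinates are linearly
independent entire functions. Hence $\Delta$ is not identically zero. From
\begin{equation}\label{deriv}
E^{(j)}(z)=e^{-z\Theta}\Bigl(\frac{d}{dz}-\Theta\Bigr)^jP(z)
\end{equation}
we see that $\Delta$ is an exponential times a polynomial of degree at most $uN$.
By \eqref{vanish}, the row of $\Delta$ belonging to $i\in I(U)$ vanishes at $0$ to
order at least $c_it-u$. So if $\tau_0$ denotes the order of $\Delta$ at $z=1$,
then
\begin{equation}\label{count}
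c(U)\,t-u^2+\tau_0\le uN\le u(\mu+\eta)t .
\end{equation}
For large $t$ this shows that $U$ has slope at most $\mu+2\eta$, and so $U=\Omega$.
Then \eqref{count} gives $\tau_0\le\omega\eta t+\omega^2$.

Put $\tau=\lfloor\omega\eta t\rfloor+\omega^2+\omega$. The non-zero number
$\Delta^{(\tau_0)}(1)$ is a sum of determinants whose columns are among
$E(1),E'(1),\dots,E^{(\tau)}(1)$. These vectors therefore span $\Omega\otimes\R$.
\smallskip

\textbf{Step 4: Estimates.} For $0\le j\le\tau$ put
\[
y_j=N!\,b^j\,e^{\Theta}E^{(j)}(1).
\]
By \eqref{deriv} the $y_j$ lie in $\Omega\cap\Z^v$. They span $\Omega$, because
$e^\Theta$ is an automorphism of $\Omega\otimes\R$. By \eqref{size} and
\eqref{deriv},
\[
\|y_j\|\le N!\,e^{O(t)}=Q^{\mu+\eta+o(1)}.
\]
Next let $k_i=\max(0,\lceil c_it\rceil-\tau)$. By \eqref{vanish} and \eqref{size},
\[
\bigl|f_i\bigl(E^{(j)}(1)\bigr)\bigr|
=\Bigl|\sum_{k\ge k_i}\frac{f_i\bigl(E^{(j+k)}(0)\bigr)}{k!}\Bigr|
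\le\frac{e^{O(t)}}{k_i!}.
\]
We have $\log k_i!\ge(c_i-\omega\eta)t\log t-O(t)$. This is trivial if
$c_i\le\omega\eta$, and follows from Stirling's formula otherwise. Hence
\[
|f_i(e^{-\Theta}y_j)|\le Q^{\mu+(\omega+1)\eta-c_i+o(1)}.
\]
By \eqref{eta}, the $y_j$ satisfy the required bounds when $Q$ is large.
\end{proof}

\subsection{A general family of linear forms}

We now allow the coefficients of the forms to be arbitrary rational functions of
$e^\beta$. A dot denotes the standard bilinear product.

\begin{theorem}[Small Linear Forms]\label{th-forms}
Let $\beta\ne0$ be a real algebraic number of degree $d$. Let
$\ell_1,\dots,\ell_s\in\Q(T)^w$, let $c_1,\dots,c_s\ge0$ be real numbers, and let
\[
\sigma>\frac{d\,(c_1+\cdots+c_s)}{w}.
\]
Then there is a subspace $W_0\ne0$ of $\Q^w$ with the following property. For every
sufficiently large real $Q$, the space $W_0$ is spanned by vectors $a\in\Z^w$
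satisfying
\[
\|a\|\le Q^\sigma,\qquad|\ell_i(e^\beta)\cdot a|\le Q^{\sigma-c_i}\quad(1\le i\le s).
\]
\end{theorem}

The space $W_0$ does not depend on $Q$, which is essential in the applications.

\begin{proof}
Since $\sigma$ can be decreased slightly, it suffices to prove the bounds up to
constant factors. No non-zero polynomial in $\Q[T]$ vanishes at $e^\beta$. So we
may clear denominators, and assume that the entries of the $\ell_i$ are
polynomials of degree at most $g$, where $g\ge1$.

Let $\beta=\beta_1,\dots,\beta_d$ be the conjugates of $\beta$. For $M\ge0$ define
\[
\Lambda_M=\{m_1\beta_1+\cdots+m_d\beta_d:\ m_k\in\Z,\ 0\le m_k\le M\},\qquad
\chi_M(T)=\prod_{\lambda\in\Lambda_M}(T-\lambda).
\]
The set $\Lambda_M$ is Galois stable, so $\chi_M\in\Q[T]$. Its cardinality $L_M$ is
at most $(M+1)^d$, and so does not grow exponentially. Hence $L_{M+g}/L_M$ comes
arbitrarily close to $1$, and we can fix $M$ with
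\begin{equation}\label{chooseM}
\sigma>\frac{d\,L_{M+g}\,(c_1+\cdots+c_s)}{w\,L_M}.
\end{equation}

Let $V$ be the space of vectors $x\in\Q[[y]]^w$ with $\chi_M(d/dy)\,x=0$. We
identify $V$ with $\Q^{wL_M}$ by means of the initial values
$x(0),\dots,x^{(L_M-1)}(0)$. The elements of $V\otimes\C$ are the entire functions
$\sum_{\lambda\in\Lambda_M}a_\lambda e^{\lambda y}$ with $a_\lambda\in\C^w$. Thus
$\Theta=d/dy$ is an endomorphism of $V$ which is diagonalizable over $\C$, and
\[
(e^{-\Theta}x)(y)=x(y-1).
\]

For $x\in V\otimes\R$ put
\[
F_{i,x}(y)=\ell_i(e^{\beta y})\cdot x(y).
\]
When $x\in V$, the Taylor coefficients of $F_{i,x}$ at $0$ lie in $\Q(\beta)$. So
there are linear forms $f_{i,k,l}$ on $V$, with rational coefficients, such that
\[
F_{i,x}^{(k)}(0)=\sum_{l=0}^{d-1}\beta^lf_{i,k,l}(x)\qquad(0\le k<L_{M+g}).
\]
By linearity this identity holds for all $x\in V\otimes\R$. The function $F_{i,x}$
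is annihilated by $\chi_{M+g}(d/dy)$, so its value at $1$ is a fixed linear
combination of these $L_{M+g}$ derivatives. Consequently
\begin{equation}\label{control}
|F_{i,x}(1)|\ll\max_{k,l}|f_{i,k,l}(x)|\qquad(x\in V\otimes\R).
\end{equation}

Give each of the $dL_{M+g}$ forms $f_{i,k,l}$ the weight $c_i$. By
\eqref{chooseM}, Proposition \ref{prop-siegel} applies and yields a subspace
$\Omega$. Put
\[
W_0=\{x(0):x\in\Omega\}.
\]
As $\Omega$ is non-zero and closed under differentiation, $W_0\ne0$. Let $x$ run
over the spanning vectors of $\Omega$ given by the proposition. Then the vectors
$a=x(0)$ lie in $\Z^w$, span $W_0$, and have $\|a\|\le Q^\sigma$. Finally,
\[
\ell_i(e^\beta)\cdot a=F_{i,\,e^{-\Theta}x}(1),
\]
which is $O(Q^{\sigma-c_i})$ by \eqref{control}.
\end{proof}

\section{Rational Targets and the Optimal Exponent}\label{sec4}

The Diophantine content of Theorem \ref{th-rat} is the following statement. Its
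case $\theta=0$ is the classical fact that $e^r$ has irrationality exponent $2$.

\begin{theorem}[Second Order Approximation]\label{th-second}
Let $r$ be a non-zero rational number, let $\alpha=e^r$, and let
$\theta\in\Q(\alpha)$ and $\delta>0$. For all sufficiently large integers $q$ and
all integers $p$,
\[
|q(p-\alpha q)-\theta|>q^{-\delta}.
\]
\end{theorem}

Before proving it, we deduce the first main theorem.

\begin{proof}[Proof of Theorem \ref{th-rat}]
Put $\alpha=e^r$, $p=2m+1$ and $q=2n+1$.

(i) We may assume $\delta\le1$. If $|H_m-H_n-r|\le n^{-2-\delta}$, then
Proposition \ref{prop-curve} with $J=2$ gives
\[
p=\alpha q+\phi_1(\alpha)q^{-1}+O(q^{-1-\delta}).
\]
Thus $q(p-\alpha q)-\phi_1(\alpha)=O(q^{-\delta})$. For large $q$ this contradicts
Theorem \ref{th-second}, applied with $\theta=\phi_1(\alpha)$ and with $\delta/2$
in place of $\delta$.

(ii) Let $p_k/q_k$ be the convergents of the irrational number $\alpha$. The
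vectors $(p_k,q_k)$ and $(p_{k+1},q_{k+1})$ form a basis of $\Z^2$. So one of them,
or their sum, is a pair $(p,q)$ of odd integers. In each case
$q_k\le q\le2q_{k+1}$ and $|p-\alpha q|\le2/q_{k+1}\le4/q$. By
Proposition \ref{prop-curve} we get $p-x_r(q)=O(1/q)$, and then
$H_m-H_n-r=O(q^{-2})$. Now let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-second}]
We may assume $\delta\le1$. Suppose there are pairs $(p,q)$, with $q$ arbitrarily
large, such that $\lambda=p-\alpha q$ satisfies
\[
|q\lambda-\theta|\le q^{-\delta}.
\]
In particular $\lambda=O(1/q)$.

To a vector $a=(a_0,a_1,a_2,a_3)\in\Q^4$ attach the polynomials
\[
A(T)=a_0+a_1T+a_2T^2,\qquad R_a(X,Y)=Y^2A(X/Y)+a_3 .
\]
Taylor's formula at $\alpha$ gives
\begin{equation}\label{four}
R_a(p,q)=q^2A(\alpha)+\bigl(a_3+\theta A'(\alpha)\bigr)
+(q\lambda-\theta)A'(\alpha)+\lambda^2a_2 .
\end{equation}
The expressions
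\[
A(\alpha),\qquad a_3+\theta A'(\alpha),\qquad A'(\alpha)
\]
are linear forms in $a$ with coefficients in $\Q(\alpha)$. Give them the weights
$4$, $2$ and $2-\delta$ respectively, and put
\[
\sigma=2-\frac\delta5>\frac{4+2+(2-\delta)}4 .
\]
Apply Theorem \ref{th-forms} with $\beta=r$, $d=1$, $w=4$ and $Q=q$. For each of
the resulting integer vectors $a$, all four terms on the right of \eqref{four} are
$O(q^{\sigma-2})=O(q^{-\delta/5})$. Since $R_a(p,q)$ is an integer, it is zero when
$q$ is large. These vectors span $W_0$, so $R_a(p,q)=0$ for every $a\in W_0$.

Now fix a non-zero $a\in W_0$. Dividing the equation $R_a(p,q)=0$ by $q^2$ and
letting $q\to\infty$, we find $A(\alpha)=0$. As $\alpha$ is transcendental, $A=0$.
But then $a_3=R_a(p,q)=0$ as well, a contradiction.
\end{proof}

\section{Algebraic Targets}\label{sec5}

For a target of degree $d$ we must make up for the factor $d$ in
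Theorem \ref{th-forms}. We do so by using polynomials of large degree, and by
following the curve of Proposition \ref{prop-curve} to higher order.

\begin{proof}[Proof of Theorem \ref{th-alg}]
Put $\alpha=e^\beta$ and $\kappa=9d/4+\delta$. Suppose that
$|H_m-H_n-\beta|\le n^{-\kappa}$ for pairs $(m,n)$ with $n$ arbitrarily large, and
write $p=2m+1$, $q=2n+1$. Fix an integer $J\ge\kappa/2$, and set
\[
\Phi(T,\xi)=\sum_{j<J}\phi_j(T)\xi^{2j},\qquad
\lambda=\frac pq-\Phi(\alpha,1/q).
\]
Proposition \ref{prop-curve} shows that
\begin{equation}\label{lambda}
\lambda=O(q^{-\kappa}).
\end{equation}

Let $D$ be a large integer, to be fixed below. Identify $\Q^w$, where
$w=\binom{D+2}2$, with the space of polynomials $R\in\Q[X,Y]$ of total degree at
most $D$, using the basis of monomials. For indeterminates $\xi$ and $\zeta$ there
is a finite expansion
\[
\xi^D\,R\Bigl(\frac{\Phi(T,\xi)+\zeta}{\xi},\frac1\xi\Bigr)
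=\sum_{i,j\ge0}\bigl(\ell_{i,j}(T)\cdot R\bigr)\,\xi^i\zeta^j,
\qquad\ell_{i,j}\in\Q[T,T^{-1}]^w .
\]
Taking $T=\alpha$, $\xi=1/q$ and $\zeta=\lambda$ gives
\begin{equation}\label{expand}
R(p,q)=\sum_{i,j\ge0}\bigl(\ell_{i,j}(\alpha)\cdot R\bigr)\,q^{D-i}\lambda^j .
\end{equation}

Give $\ell_{i,j}$ the weight
\[
c_{i,j}=\max\Bigl(0,\ \frac{3D}2-i-\kappa j\Bigr).
\]
Comparison with an integral shows that
\[
\sum_{i,j\ge0}c_{i,j}=\frac{(3D/2)^3}{6\kappa}+O(D^2)=\frac{9D^3}{16\kappa}+O(D^2).
\]
Since $w\ge D^2/2$, it follows that
\[
\frac dw\sum_{i,j\ge0}c_{i,j}\le\frac{9d}{4\kappa}\cdot\frac D2+O(1).
\]
Because $\kappa>9d/4$, we can fix $D$, and then $\sigma$, so that
\[
\frac dw\sum_{i,j\ge0}c_{i,j}<\sigma<\frac D2 .
\]

Apply Theorem \ref{th-forms} with $Q=q$, and let $R\in\Z[X,Y]$ be one of the
resulting polynomials. We have $c_{i,j}+i+\kappa j\ge3D/2$ for all $i$ and $j$. So
by \eqref{lambda} each term of \eqref{expand} is
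\[
O\bigl(q^{\sigma-c_{i,j}+D-i-\kappa j}\bigr)=O\bigl(q^{\sigma-D/2}\bigr).
\]
Hence the integer $R(p,q)$ is zero when $q$ is large. These polynomials span
$W_0$, so every polynomial in $W_0$ vanishes at $(p,q)$.

Fix a non-zero $R\in W_0$, and let $R^*$ be its homogeneous part of highest degree.
Divide the equation $R(p,q)=0$ by $q^{\deg R}$ and let $q\to\infty$. Since
$p/q\to\alpha$, we obtain $R^*(\alpha,1)=0$. This contradicts the transcendence of
$\alpha$.
\end{proof}

\section{Closed Formulas and the Secretary Problem}\label{sec6}

\begin{proof}[Proof of Corollary \ref{cor-formula}]
The inequality $H_m-H_{n-1}\ge r$ is equivalent to $2m+1\ge x_r(2n-1)$. So for
large $n$ its least solution is $\lceil\rho_n\rceil$, where
$\rho_n=\frac12(x_r(2n-1)-1)$. As $\phi_1(e^r)=\frac13\sinh r$,
Proposition \ref{prop-curve}(i) gives
\begin{equation}\label{rho}
\rho_n=e^r\Bigl(n-\frac12\Bigr)-\frac12+\frac{\sinh r}{12n}+O(n^{-2}).
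\end{equation}
Let $m$ be an integer nearest to $\rho_n$. By Proposition \ref{prop-curve}(ii) and
Theorem \ref{th-rat}(i) with $\delta=\frac12$,
\[
|m-\rho_n|\gg n\,|H_m-H_{n-1}-r|\gg n^{-3/2}.
\]
For large $n$ this exceeds the error term in \eqref{rho}, so omitting that term
does not change the ceiling.
\end{proof}

In the secretary problem with $n\ge3$ candidates, the best strategy rejects the
first $k(n)$ candidates and then accepts the first one who is better than all
before. Here $k(n)$ is the least $k$ with $H_{n-1}-H_k\le1$. Gilbert and Mosteller
\cite{GM66} gave bounds which determine $k(n)$ for most $n$. Taking $r=-1$ in
Corollary \ref{cor-formula} leaves at most finitely many exceptions.

\begin{corollary}
For all sufficiently large $n$,
\[
k(n)=\Bigl\lceil\frac{2n-1}{2e}-\frac12-\frac{\sinh1}{12n}\Bigr\rceil .
\]
\end{corollary}

The effect of the last term is visible at $n=97$, where $k(97)=35$. There
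$\frac{193}{2e}-\frac12=35.00036\ldots$, and subtracting $\frac{\sinh1}{1164}$
gives $34.99935\ldots$.

\end{document}
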